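\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[defn]{Proposition}
\newtheorem{rem}[defn]{Remark}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\coarseM}{\mathrm{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\st}{\mathrm{s}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Moduli schemes of generically simple and semistable\\ modules on noncommutative projective schemes}
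\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $A$ be a noetherian graded algebra over a field $k$. Following Artin and Zhang \cite{az1}, one regards the finitely generated graded $A$-modules, up to modules of finite length, as the coherent sheaves on a noncommutative projective scheme. We construct projective moduli schemes for such sheaves.

If $A$ is the homogeneous coordinate ring of a sheaf of orders on a projective variety, then Hoffmann and Stuhler \cite[Theorem 2.4]{hs} have shown that the generically simple torsion free modules with a given Hilbert polynomial have a projective coarse moduli scheme, with no stability condition. In that case $A$ is a finite module over its centre, and the proof takes place on the underlying commutative variety. We show that it suffices for $A$ to \emph{specialize} to an algebra which is finite over its centre, possibly in another characteristic. Under this hypothesis alone, the semistable modules with any given Hilbert polynomial have a projective moduli scheme (theorem \ref{main}). There is no restriction on their rank, on the dimension of their support, or on the characteristic. If $A$ is prime, then the generically simple torsion free modules again need no stability condition (theorem \ref{simple}).

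The hypothesis holds for homogenized Weyl algebras and enveloping algebras, for quantum projective spaces and quantum matrices, and for Sklyanin algebras, in all dimensions and for all values of the parameters. It also holds for every flat formal deformation of the algebras considered in \cite{hs}. We work over a base ring, and we allow $\ZZ$-algebras in place of graded algebras, because the twisting functor need not deform along with a category of sheaves \cite{vdb}.

The setup is explained in section \ref{modules}, where we also prove a semistable reduction theorem. It is used in section \ref{bounded} to transport boundedness from the special algebra to $A$. In section \ref{construction}, we obtain the moduli scheme as a union of connected components of a moduli scheme of finite-dimensional modules. Section \ref{examples} treats generically simple modules and the examples.

For algebras finite over their centres, moduli of semistable modules come from the work of Simpson \cite[Theorem 4.7]{simpson} and Langer \cite{langer1, langer2}; see also \cite{langer3, liu}. Beyond that case, Nevins and Stafford \cite{ns} constructed projective moduli schemes of torsion free sheaves on noncommutative planes, and Rains \cite{rains} did so for sheaves of rank zero and one on a large class of noncommutative surfaces. Artin and Zhang \cite{az2} constructed Hilbert schemes in any dimension, as countable unions of projective schemes. We know of no earlier boundedness or projectivity theorem for semistable sheaves on noncommutative projective schemes of arbitrary dimension that are not finite over their centres.

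Our proof owes several ideas to earlier work. The semistable reduction is Langton's \cite{langton}, in the form given in \cite[2.B]{hl}. Boundedness over the special algebra rests on Langer's theorem \cite{langer1}, as in \cite{hs}. The comparison with King's moduli of representations \cite{king} is modelled on the commutative constructions of \'Alvarez-C\'onsul and King \cite{ack} and of Behrend, Ciocan-Fontanine, Hwang and Rose \cite{bchr}. The study of a graded algebra through its reductions to finite fields goes back to Artin, Tate and Van den Bergh \cite{atv}, and reduction to orders in finite characteristic is also used in \cite{rains}.

\section{Families of modules and their specializations} \label{modules}

Let $B$ be a commutative noetherian ring. A \emph{$\ZZ$-algebra} over $B$ is an associative $B$-algebra $A = \bigoplus_{i \geq j} A_{ij}$, indexed by pairs of integers, whose components multiply like matrix entries and which has local units $e_n \in A_{nn}$. We always require the $A_{ij}$ to be finitely generated projective $B$-modules. An $A$-module is a left module $E = \bigoplus_n E_n$ with $E_n = e_n E$. It is \emph{free} if it is a finite direct sum of modules $Ae_n$; the generator $e_n$ has degree $n$.

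A graded algebra $\bigoplus_{n \geq 0} A_n$ gives a $\ZZ$-algebra with $A_{ij} = A_{i-j}$, whose modules are the graded modules. The reader may keep this case in mind throughout. A ring, field or scheme in the subscript denotes base change. Two modules have the \emph{same tail} if $E_{\geq n} \cong E'_{\geq n}$ for some $n$.

We call a graded algebra over a field \emph{centrally finite} if it is finitely generated as an algebra and is a finite module over its centre.

\begin{defn} \label{hypothesis}
A $\ZZ$-algebra $A$ over $B$ \emph{has a centrally finite specialization} if there are
\begin{itemize}
\item[1.] a noetherian local ring $R$ with residue field $\kappa$, and a $\ZZ$-algebra $A'$ over $R$ such that $A'_\kappa$ comes from a centrally finite graded algebra;
\item[2.] a faithfully flat $B$-algebra $B'$ and a homomorphism $R \to B'$ such that $A_{B'} \cong A'_{B'}$.
\end{itemize}
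\end{defn}

The main cases are that $B = R$, or that $B \subseteq B'$ is a field extension. We fix such data in sections \ref{modules}--\ref{construction}, and we make two normalizations.

First, we assume that $R$ is complete, replacing $B'$ by $B' \otimes_R \hat R$.

Second, the centre of $A'_\kappa$ is finitely generated by the Artin--Tate lemma. Hence $A'_\kappa$ is finite over a subalgebra generated by finitely many central elements of one degree $D \geq 1$. We merge the indices $nD, \ldots, nD+D-1$ into a single index $n$. This replaces $A$ by a $\ZZ$-algebra of block matrices and does not change the category of modules. The closed fibre still comes from a graded algebra, with the matrices $((A'_\kappa)_{nD+i-j})_{0 \leq i,j < D}$ in degree $n$. So we may assume that
\begin{equation} \label{centre}
A'_\kappa \text{ is finite over } C = \kappa[x_0, \ldots, x_s], \text{ with the $x_i$ central of degree one.}
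\end{equation}

Every field over $B$ has an extension which is a $B'$-algebra, and hence a field over $R$. Statements about modules over fields that are insensitive to field extensions therefore need only be proved for $B = R$ and $A = A'$. An algebraically closed extension of $\kappa$ is called a \emph{special field}. A \emph{test ring} is a complete discrete valuation ring $V$ with algebraically closed residue field, together with a local homomorphism $R \to V$.

Put $J_n := (Ae_n)_{>n}$ and $\Sigma_n := Ae_n/J_n$. Let $\Sigma^n := e_nA / \bigoplus_{j<n} A_{nj}$ be the analogous right module. These modules, and all $(Ae_j)_{\geq n}$, have resolutions by finitely generated free modules. Indeed, this holds over $\kappa$ by (\ref{centre}), lifts to $R$ by flatness and Nakayama's lemma in each degree, and descends from $B'$ to $B$. Such resolutions remain exact after any base change.

\begin{lemma} \label{limit}
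Let $V$ be a valuation ring over $B$, with quotient field $K$ and residue field $l$. Let $L$ be an $A_V$-module whose components are finite free over $V$. For every submodule $H \subseteq L_K$, the module $(H \cap L)_l$ is a submodule of $L_l$ with the same Hilbert function as $H$. If it is finitely generated, then so is $H$.
\end{lemma}
\begin{proof}
The $V$-module $L_n/(H_n \cap L_n)$ is finitely generated and torsion free, hence free. So $H_n \cap L_n$ is a direct summand of $L_n$. Generators lift by Nakayama's lemma.
\end{proof}

Let $E$ be a finitely generated module over $A_K$ for a field $K$. The lemma has two consequences.

For the first, take $B = R$, choose a valuation ring $V$ of $K$ dominating the image of $R$, and let $L \subseteq E$ be spanned over $A_V$ by a finite set of generators. Then $L_l$ is finitely generated over $C_l$. Hence \emph{$E$ is noetherian, and $\dim E_n$ is a polynomial $P(E;n)$ for $n \gg 0$}.

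For the second, let $K$ be algebraically closed. Every extension $K'$ of $K$ has a valuation ring containing $K$ with residue field $K$. Hence \emph{every submodule of $E_{K'}$ has the same Hilbert function as some submodule of $E$}.

We order polynomials by their values for $n \gg 0$. Fix a polynomial $P > 0$ of degree $d$, with leading coefficient $r/d!$. For a module $H$ with $\deg P(H) \leq d$, let $r(H)/d!$ be the coefficient of $n^d$ in $P(H)$, and put
\[
\delta(H) := P(H) - \frac{r(H)}{r}\, P.
\]
This polynomial has degree less than $d$, and its coefficients have bounded denominators. It is additive in short exact sequences. If $r(H) = 0$, then $\delta(H) = P(H) \geq 0$.

\begin{defn}
A finitely generated $A_K$-module $E$ with $P(E) = P$ is \emph{semistable} if $\delta(H) \leq 0$ for all submodules $H \subseteq E_{\bar K}$. It is \emph{stable} if moreover $\delta(H) = 0$ occurs only for $P(H) = 0$ and $P(H) = P$.
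\end{defn}

Both properties depend only on the tail of $E$, and both are insensitive to field extensions.

\begin{rem} \upshape
In terms of the original indexing, our Hilbert polynomial is $\sum_{i=0}^{D-1} \dim E_{nD+i}$. Suppose that the original Hilbert functions are already eventually polynomial, as for a connected graded algebra of finite global dimension with Hilbert series $(1-t)^{-a}$. The map $f \mapsto \sum_{i=0}^{D-1} f(Dn+i)$ on polynomials is linear and injective, and it preserves degrees and the order. So in this case we have defined the usual Gieseker stability, whatever $D$ is.
\end{rem}

A submodule $H \subseteq E$ is \emph{saturated} if $E/H$ has no nonzero submodule of finite length. Over an algebraically closed field, a semistable module has a \emph{Jordan--H\"older filtration}: a filtration by saturated submodules with $\delta = 0$, whose factors are stable for their own Hilbert polynomials (after discarding a submodule of finite length). To find one, choose a saturated submodule with $\delta = 0$ and minimal positive $r$, and continue with the quotient. Two semistable modules are \emph{S-equivalent} if the direct sums of these factors have the same tail.

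\begin{defn}
A \emph{family of semistable modules} with Hilbert polynomial $P$ over a noetherian $B$-scheme $S$ is a quasi-coherent, locally finitely generated $A_S$-module $\calE$ such that $\calE_n$ is locally free for $n \gg 0$, and all fibres $\calE_s$ are semistable with Hilbert polynomial $P$.
\end{defn}

The moduli functor $\calM_{A;P}$ sends $S$ to the set of such families, where families with the same tail are identified.

\begin{prop} \label{langton}
Let $B = R$, and let $V$ be a test ring with quotient field $K$ and residue field $l$. Every semistable $A_K$-module $E$ contains a finitely generated $A_V$-submodule $L$ such that $KL = E$ and $L_l$ is semistable.
\end{prop}
\begin{proof}
We call a finitely generated $A_V$-submodule spanning $E$ a lattice. Let $\pi \in V$ be a uniformizer, and write $\bar L := L/\pi L$. For $j \geq 0$, let $\delta_j$ be obtained from $\delta$ by deleting the terms of degree less than $j$.

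We claim that $\bar L$ has a submodule $I$ with the following properties:
\begin{itemize}
\item[a)] $\delta_j(H) \leq \delta_j(I)$ for all $H \subseteq I$;
\item[b)] $\delta_j(H) < 0$ for all $0 \neq H \subseteq \bar L/I$.
\end{itemize}
Choose $I$ maximal with property a. If b fails, choose a counterexample $H$ with $r(H)$ minimal. Every $H' \subseteq H$ satisfies $\delta_j(H') \leq \delta_j(H)$. This follows from the minimality if $r(H') < r(H)$, and from $r(H/H') = 0$ otherwise. By additivity, the preimage of $H$ in $\bar L$ has property a, a contradiction. This proves the claim. Note that $I$ maximizes $\delta_j$ among all submodules of $\bar L$.

In particular, $\delta = \delta_0$ has a maximum $\beta(L) \geq 0$ on the submodules of $\bar L$. Suppose that $\beta(L) > 0$ for every lattice. Choose a lattice $L^0$ for which the degree $j \leq d-1$ of $\beta(L^0)$ is minimal, and then its leading coefficient is minimal. The maximum of $\delta_j$ is positive for $L^0$, and it is at least as large for every other lattice.

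Given $L^n$, choose $I^n \subseteq \bar L^n$ as in the claim, put $Q^n := \bar L^n/I^n$, and let $L^{n+1} \subseteq L^n$ be the preimage of $I^n$. Multiplication by $\pi$ gives an exact sequence
\begin{equation} \label{modification}
0 \longrightarrow Q^n \longrightarrow \bar L^{n+1} \longrightarrow I^n \longrightarrow 0,
\end{equation}
so $L^{n+1}$ is again a lattice. By a and b,
\[
\delta_j(I^{n+1}) = \delta_j(I^{n+1} \cap Q^n) + \delta_j\big(\im(I^{n+1} \to I^n)\big) \leq \delta_j(I^n),
\]
with strict inequality unless $I^{n+1} \cap Q^n = 0$. The choice of $L^0$ forces equality for all $n$. We obtain inclusions $Q^0 \subseteq Q^1 \subseteq \ldots$ along which $\delta_j$ is constant.

The numbers $r(Q^n) \leq r$ are eventually constant; dropping finitely many terms, we assume that they are constant. Then $P(Q^{n+1}/Q^n)$ is zero or has degree less than $j \leq d-1$. By b, no $Q^n$ has a nonzero submodule with $r = 0$. Since $C$ is central, it follows that $Q^n$ defines a pure $d$-dimensional sheaf on $\PP^s_l$ and embeds into the module of twisted global sections of this sheaf. These sheaves agree in codimension one on their support, so they have a common reflexive hull $F$ \cite[1.1]{hl}. If $E$ vanishes in degrees less than $a$, then all $Q^n$ lie in the finitely generated $C_l$-module $\bigoplus_{t \geq a} H^0(F(t))$. Hence the chain is stationary.

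After dropping finitely many terms again, we have $Q^n = Q^{n+1}$ for all $n$. By (\ref{modification}), the maps $I^{n+1} \to I^n$ are then bijective. This means
\[
L^{n+1} = L^{n+2} + \pi L^n \qquad \text{and} \qquad L^{n+2} \cap \pi L^n = \pi L^{n+1}.
\]
Put $H := \bigcap_n L^n$. The first equation gives $L^n = L^{n+1} + \pi^n L^0$ by induction. Since $V$ is complete, $H$ therefore maps onto $L^1/\pi L^0 = I^0$. The second equation gives $H \cap \pi L^0 = \pi H$. Thus $H/\pi H \cong I^0$, and the submodule $KH \subseteq E$ has $\delta(KH) = \delta(I^0) > 0$. This contradicts the semistability of $E$.
\end{proof}

\section{Boundedness} \label{bounded}

We begin over a special field $l$. A finitely generated module $E$ over $A'_l$ defines a coherent sheaf $F$ on $\PP^s_l$, which is a module over the sheaf of algebras $\calA$ defined by $A'_l$. We write $\Gamma_{\geq m} F := \bigoplus_{n \geq m} H^0(F(n))$; this module has the same tail as $E$. Let $\rho \geq 0$ be a bound for the Castelnuovo--Mumford regularity of $A'_\kappa$ as a $C$-module. In particular, $A'_\kappa$ is generated over $C$ in degrees at most $\rho$.

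For a $d$-dimensional sheaf with Hilbert polynomial $\sum \alpha_i n^i/i!$, the slope is $\mu := \alpha_{d-1}/\alpha_d$. We use two boundedness theorems for sheaves on $\PP^s$.
\begin{itemize}
\item Pure sheaves with a fixed Hilbert polynomial, whose nonzero subsheaves have slopes bounded from above, form a bounded family (Langer \cite[Section 4]{langer1}).
\item Pure $d$-dimensional quotients of a bounded family of $d$-dimensional sheaves form a bounded family if their slopes are bounded from above (Grothendieck, see \cite[Lemma 1.7.9]{hl}).
\end{itemize}
The resulting bounds hold over all special fields at once. Indeed, any finite collection of sheaves is defined over a finitely generated extension of $\kappa$, and all these extensions embed into one special field.

The following is a version for $\calA$-modules of Le Potier's estimate \cite[Theorem 4.4.1]{hl}.

\begin{prop} \label{special}
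There is an integer $m_0$ with the following properties. Let $F$ be the sheaf of a semistable module with Hilbert polynomial $P$ over a special field, and let $m \geq m_0$.
\begin{itemize}
\item[i)] $F$ is $m$-regular.
\item[ii)] Every $\calA$-submodule $F' \subseteq F$ satisfies $h^0(F'(m)) \leq r(F') P(m)/r$, and equality implies $\delta(F') = 0$.
\end{itemize}
\end{prop}
\begin{proof}
This is clear for $d = 0$, so let $d \geq 1$.

i) The largest subsheaf of $F$ of dimension less than $d$ is an $\calA$-submodule, so it vanishes. Let $F_1 \subseteq F$ be the maximal destabilizing $\calO$-subsheaf for the slope. The pure sheaf $\calA F_1 \subseteq F$ is a quotient of a direct sum of copies of $F_1(-\rho)$. Hence
\[
\mu(F_1) - \rho \leq \mu(\calA F_1) \leq \mu(F).
\]
By Langer's theorem, the sheaves $F$ are bounded. So they are all $m_1$-regular for some $m_1$.

ii) Choose a finite linear projection $\varphi$ from the support of $F$ to $\PP^d$. The sheaf $\varphi_* F$ is torsion free of rank $r$, has Hilbert polynomial $P$, and is $m_1$-regular. So it contains $\calO(-m_1)^r$. The divisor $\Delta$ of the cokernel has a degree that depends only on $P$ and $m_1$. We have $\varphi_* F \subseteq \calO(-m_1)^r \otimes \calO(\Delta)$, as can be checked in codimension one. Thus $\varphi_* F \subseteq \calO(a)^r$ with $a$ independent of $F$.

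Let $r' := r(F') \geq 1$. The coordinate flag of $\calO(a)^r$ induces a filtration of $\varphi_* F'$ with exactly $r'$ nonzero factors. Their double duals are line bundles $\calO(a - b_i)$ with $b_i \geq 0$. Choose $b$ so large that
\[
(r'-1) \binom{m+a+d}{d} + \binom{m+a-b+d}{d} < \frac{r'}{r}\, P(m)
\]
for all $1 \leq r' \leq r$ and $m \gg 0$. This is possible by comparing the coefficients of $m^{d-1}$. If some $b_i \geq b$, then the left hand side bounds $h^0(F'(m))$, and we are done.

Otherwise $\mu(F')$ is bounded from below. Let $F''/F'$ be the largest subsheaf of $F/F'$ of dimension less than $d$. By Grothendieck's lemma, the $\calA$-submodules $F''$ arising in this way are bounded. So they have finitely many Hilbert polynomials and are uniformly regular. For $m$ beyond a uniform bound, we get
\[
h^0(F'(m)) \leq h^0(F''(m)) = P(F''; m) \leq \frac{r'}{r}\, P(m),
\]
with equality on the right only if $\delta(F'') = 0$. Equality on the left implies $F' = F''$, because $F''(m)$ is globally generated.
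\end{proof}

We enlarge $m_0$ so that $P(n) > 0$ for $n \geq m_0$, and we put $c := 2\rho + 2$. Over a general field, there is no commutative scheme on which to take global sections. The next definition provides a substitute for $\Gamma_{\geq m} F$.

\begin{defn}
Let $m \geq m_0$. An \emph{$m$-model} over a field $K$ is a semistable $A_K$-module $E$ such that
\begin{itemize}
\item[1.] $E_n = 0$ for $n < m$, and $\dim E_n = P(n)$ for $n \geq m$;
\item[2.] $\Tor_i(\Sigma^n, E) = 0$ for $i \leq 2$ and $n > m + c$;
\item[3.] $\Ext^i(\Sigma_n, E) = 0$ for $i \leq 2$ and $n \geq m$.
\end{itemize}
A \emph{family of $m$-models} is a module whose components are locally free of finite rank and whose fibres are $m$-models.
\end{defn}

These conditions are insensitive to field extensions. Condition 2 says that there is an exact sequence
\begin{equation} \label{presentation}
\Phi_2 \longrightarrow \Phi_1 \longrightarrow \Phi_0 \longrightarrow E \longrightarrow 0
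\end{equation}
in which the $\Phi_i$ are free, with generators in degrees between $m$ and $m+c$. Condition 3 says that
\begin{equation} \label{sections}
E_n = \Hom(J_n, E) \quad \text{and} \quad \Ext^1(J_n, E) = 0 \qquad \text{for } n \geq m.
\end{equation}
So an $m$-model has no nonzero submodule of finite length. Moreover, if $H$ vanishes in degrees less than $m$, then every homomorphism $f: H_{>n} \to E$ extends uniquely to $H$: an element $x \in H_n$ goes to the map $a \mapsto f(ax)$ in $\Hom(J_n, E)$, and we continue downwards. In particular, an $m$-model is determined by its tail.

\begin{lemma} \label{specialmodel}
In the situation of proposition \ref{special}, $E := \Gamma_{\geq m} F$ is an $m$-model.
\end{lemma}
\begin{proof}
Condition 1 holds, and $E$ has regularity at most $m$ over $C_l$.

A module of regularity at most $t$ is a quotient of a free $A'_l$-module with generators in degrees at most $t$. The kernel then has regularity at most $t + \rho + 1$. Applying this twice, we obtain (\ref{presentation}).

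The \v{C}ech complex $0 \to E \to \bigoplus_i E[x_i^{-1}] \to \ldots$ is a finite complex of $A'_l$-modules, and it is exact in degrees at least $m$. For $n \geq m$, the module $\Sigma_n$ has a free resolution with generators in degrees at least $m$. So it suffices to show that the groups $\Ext^*(\Sigma_n, -)$ vanish on the localized terms. On the direct sum of these groups over all $n$, some central element $x_i$ acts both invertibly and as zero. This proves condition 3.
\end{proof}

We pass to families by means of the following fact from linear algebra. Let $M'' \to M' \to M$ be a complex of finite free modules over a local ring which is exact over the residue field. Then
\begin{equation} \label{split}
\parbox{0.82\textwidth}{$M' = M_1 \oplus M_2$, where $M_1$ is the image of $M''$, and $M_2$ maps isomorphically onto a direct summand of $M$.}
\end{equation}
To see this, lift a basis of the image over the residue field to elements of the image, and complete these to a basis of $M'$. In particular, the complex is exact after every base change. The kernel of the first map and the cokernel of the second map are free, and they commute with base change.

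\begin{lemma} \label{local}
Let $T$ be a local $B$-algebra, and let $\calE$ be an $A_T$-module with finite free components.
\begin{itemize}
\item[i)] If the closed fibre of $\calE$ is an $m$-model, then so is every fibre.
\item[ii)] Suppose that $\calE$ vanishes in degrees at most $n$, and that its closed fibre is $E_{>n}$ for an $m$-model $E$ with $m \leq n$. Put
\[
\calE^+ := \Hom(J_n, \calE) \oplus \calE,
\]
with the first summand in degree $n$. Then $\calE^+$ is a module with finite free components. Its formation commutes with base change, and its closed fibre is $E_{\geq n}$.
\end{itemize}
\end{lemma}
\begin{proof}
i) Finite generation follows from Nakayama's lemma. Each group in conditions 2 and 3 is computed by a complex of finite free $T$-modules, so (\ref{split}) applies. Every field over $T$ has a valuation ring dominating the image of $T$. So lemma \ref{limit} shows that all fibres are semistable.

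ii) An element $a \in A_{in}$ acts on $f \in \Hom(J_n, \calE)$ by $af := f(a)$ if $i > n$, and by $(af)(b) := f(ba)$ if $i = n$. Choose a free resolution $\Psi_\bullet$ of $J_n$ with generators in degrees greater than $n$. The complex $\Hom(\Psi_\bullet, \calE)$ consists of finite free $T$-modules, and its closed fibre is $\Hom(\Psi_\bullet, E)$. By (\ref{sections}), this fibre has $H^0 = E_n$ and $H^1 = 0$. Now apply (\ref{split}).
\end{proof}

\begin{prop} \label{models}
Let $m \geq m_0$.
\begin{itemize}
\item[i)] Let $B = R$, and let $V$ be a test ring. Every semistable module with Hilbert polynomial $P$ over the quotient field of $V$ has the same tail as the generic fibre of a family of $m$-models over $V$.
\item[ii)] Over any field, every semistable module with Hilbert polynomial $P$ has the same tail as an $m$-model $E$. For $m' \geq m$, the module $E_{\geq m'}$ is an $m'$-model.
\item[iii)] Let $B = R$. Every $m$-model becomes isomorphic, over a common extension field, to the generic fibre of a family of $m$-models over a test ring.
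\end{itemize}
\end{prop}
\begin{proof}
i) Choose $L$ as in proposition \ref{langton}, and let $F$ be the sheaf of its closed fibre. For some $m' \geq m$, the closed fibre of $L_{\geq m'}$ is $\Gamma_{\geq m'} F$. Applying lemma \ref{local}.ii repeatedly, we extend $L_{\geq m'}$ to a module $\calE$ with closed fibre $\Gamma_{\geq m} F$. By lemmas \ref{specialmodel} and \ref{local}.i, $\calE$ is a family of $m$-models. For the same reason, $\calE_{\geq m''}$ is a family of $m''$-models for every $m'' \geq m$.

ii) and iii) Let $H$ be a semistable module. Since $H$ is finitely presented, after a field extension it comes from a finitely generated extension of a residue field of $R$. This field embeds over $R$ into the quotient field of a test ring \cite[II.7.1.7 and $0_{\mathrm{III}}$.10.3.1]{ega}. By i, the assertions hold over some extension field. There the $m$-model arises from $H_{\geq m'}$, for $m' \gg 0$, by repeating the operation $(-)^+$. This operation commutes with field extensions, so the $m$-model is defined over the original field.
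\end{proof}

By (\ref{presentation}), the semistable modules with Hilbert polynomial $P$ thus have, up to tails, presentations of bounded size and degree.

\begin{lemma} \label{graded}
Let $E$ be an $m$-model with a finite filtration by saturated submodules on which $\delta$ vanishes. Then the associated graded module $\gr E$ is an $m$-model.
\end{lemma}
\begin{proof}
The module $\gr E$ is semistable, by the additivity of $\delta$. It satisfies condition 1 and has no nonzero submodule of finite length. Let $E'$ be the $m$-model with the same tail. The isomorphism of tails extends to a map $\gr E \to E'$. This map is injective, and hence bijective for dimension reasons.
\end{proof}

\section{Construction of the moduli schemes} \label{construction}

We now assume that $B$ is excellent; for example, $B$ can be a field or a complete local ring. Fix $m \geq m_0$. For $N \geq m + c$, a \emph{truncated module} is a module concentrated in the degrees $m, \ldots, N$. We write $E_{\leq N} := E/E_{>N}$ and
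\[
\theta(M) := P(N) \dim M_m - P(m) \dim M_N.
\]
A truncated module $M$ with $\theta(M) = 0$ is \emph{$\theta$-semistable} if $\theta \leq 0$ on all submodules over the algebraic closure. It is \emph{$\theta$-stable} if moreover $\theta < 0$ on all nonzero proper ones. Two $\theta$-semistable modules over an algebraically closed field are \emph{S-equivalent} if they have the same $\theta$-stable composition factors \cite{king}.

\begin{prop} \label{theta}
The following holds for all sufficiently large $N$.
\begin{itemize}
\item[i)] If $E$ is an $m$-model over any field, then $E_{\leq N}$ is $\theta$-semistable.
\item[ii)] Over a special field, every submodule of $E_{\leq N}$ with $\theta = 0$ has the form $H_{\leq N}$. Here $H \subseteq E$ is saturated, generated in degree $m$, and satisfies $\delta(H) = 0$.
\end{itemize}
\end{prop}
\begin{proof}
We first work over a special field, so $E = \Gamma_{\geq m} F$. Let $M' \subseteq E_{\leq N}$ be a submodule. Put $W := M'_m$, and let $H \subseteq E$ be the submodule generated by $W$. Then
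\begin{equation} \label{difference}
\theta(M') = \theta(H_{\leq N}) - P(m) \dim (M'_N/H_N).
\end{equation}
As a module over $C$, the quotient $E/H$ has a presentation whose size and degrees are bounded independently of $E$ and $W$. By generic flatness and noetherian induction, only finitely many Hilbert functions of $H$ occur. So for all large $N$, the inequality of polynomials $\dim W \cdot P < P(m) \cdot P(H)$ implies $\theta(H_{\leq N}) < 0$.

Let $F' \subseteq F$ be the sheaf of $H$. By proposition \ref{special},
\[
\dim W \leq h^0(F'(m)) \leq r(H) P(m)/r.
\]
If $\dim W < r(H)P(m)/r$, then a comparison of leading coefficients gives $\theta(H_{\leq N}) < 0$, and hence $\theta(M') < 0$.

Otherwise $W = H^0(F'(m))$ and $\delta(F') = 0$. Then $F' \oplus F/F'$ is semistable, so $F'$ is $m$-regular. It follows that $H = \Gamma_{\geq m} F'$ and $\theta(H_{\leq N}) = 0$. By (\ref{difference}), we have $\theta(M') \leq 0$, with equality only if $M'_N = H_N$. In that case, every element of $M'/H_{\leq N}$ generates a $C$-submodule of finite length in $E/H \subseteq \Gamma_{\geq m}(F/F')$. Such a submodule is zero, so $M' = H_{\leq N}$.

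This proves both parts over special fields. Part i follows in general from proposition \ref{models}.iii and lemma \ref{limit}.
\end{proof}

Fix such an $N$. Let $Y$ be the affine $B$-scheme of truncated module structures on $\bigoplus_{n=m}^N B^{P(n)}$. (If $P$ is not integer-valued, then there are no modules to consider.) The group scheme $G := \prod_{n=m}^N \GL(P(n))$ acts on $Y$, and $\theta$ defines a character of $G$. Geometric invariant theory over $B$ \cite{seshadri}, together with \cite[Propositions 3.1 and 3.2]{king}, gives the following.
\begin{itemize}
\item The $\theta$-semistable modules form an open subscheme $Y^{\sst} \subseteq Y$, and so do the $\theta$-stable ones.
\item There is a surjective affine morphism $q: Y^{\sst} \to Z$, which is a categorical quotient over every open subscheme of $Z$. It maps closed invariant subsets to closed subsets, and disjoint ones to disjoint ones.
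\item Two geometric points have the same image if and only if the modules are S-equivalent.
\item $Z$ is projective over $Z_0 := \Spec \calO(Y)^G$, which is of finite type over $B$, and $Y \to Z_0$ is surjective.
\end{itemize}
Every truncated module over the quotient field of a discrete valuation ring over $B$ contains an invariant lattice. Hence $Z_0$ satisfies the valuative criterion for properness. Being affine, it is finite over $B$. So $Z$ is projective over $B$.

Let $U \subseteq Y^{\sst}$ be the set of points at which the module is the truncation of an $m$-model.

For a truncated module $M$, let $\Ind M$ be the module generated by $M$, subject only to the relations that hold in degrees at most $N$. The functor $\Ind$ is left adjoint to truncation, and it commutes with base change and direct sums. If $E$ vanishes in degrees less than $m$ and has generators and relations in degrees at most $N$, then $\Ind (E_{\leq N}) = E$. This applies to $m$-models. Thus a point lies in $U$ if and only if $\Ind M$ is an $m$-model for the corresponding module $M$.

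\begin{lemma} \label{induce}
Let $M$ be a truncated module with finite free components over a local $B$-algebra $T$. If its closed fibre is $E_{\leq N}$ for an $m$-model $E$, then $\Ind M$ is a family of $m$-models. In particular, $U$ is stable under generization.
\end{lemma}
\begin{proof}
Choose a sequence (\ref{presentation}) for $E$, and let $\tilde\Phi_i$ be the free $A_T$-module with the same generators as $\Phi_i$. Lift $\Phi_0 \to E_{\leq N}$ to a surjection $\tilde\Phi_0 \to M$. In degrees at most $N$, its kernel is free over $T$ and reduces to the kernel of $\Phi_0 \to E$. The generators of $\Phi_1$ have degrees at most $N$. So we can lift $\Phi_1 \to \Phi_0$ to a map from $\tilde\Phi_1$ to this kernel, and the lift is surjective in degrees at most $N$.

Repeating the argument, we obtain a complex $\tilde\Phi_2 \to \tilde\Phi_1 \to \tilde\Phi_0$ which lifts (\ref{presentation}). By (\ref{split}), the cokernel of $\tilde\Phi_1 \to \tilde\Phi_0$ is free over $T$ in \emph{every} degree. It is presented in degrees at most $N$ and has truncation $M$, so it is $\Ind M$. Its closed fibre is $E$, and lemma \ref{local}.i applies.
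\end{proof}

\begin{thm} \label{clopen}
The subset $U$ is open and closed in $Y^{\sst}$.
\end{thm}
\begin{proof}
The formation of $U \subseteq Y^{\sst}$ commutes with base change. A faithfully flat quasi-compact morphism is a quotient map of topological spaces. So we may assume $B = R$.

We first show that $U_\kappa$ is a union of fibres of $q$. Let $M$ be the truncation of an $m$-model over a special field $l$. By proposition \ref{theta}.ii and lemma \ref{graded}, the direct sum $\gr M$ of its $\theta$-stable factors lies in $U$. Let $M'$ be S-equivalent to $M$. The Rees construction gives a family over $l[t]_{(t)}$ with closed fibre $\gr M$ and generic fibre $M'_{l(t)}$. Hence $M'$ lies in $U$ by lemma \ref{induce}.

Next, let $y \in U_\kappa$ specialize to $y' \in Y^{\sst}_\kappa$. We realize this specialization by a morphism $\Spec V \to Y^{\sst}_\kappa$ from a test ring. Propositions \ref{models}.i and \ref{theta}.i give a second morphism $\Spec V \to Y^{\sst}_\kappa$, with image in $U$ and with an isomorphic generic fibre. Since $Z$ is separated, the two morphisms agree after composition with $q$. So $y' \in U_\kappa$ by the previous paragraph.

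Thus $U_\kappa$ is stable under both specialization and generization in the noetherian scheme $Y^{\sst}_\kappa$. It is therefore open and closed, and so is $q(U_\kappa)$ in $Z_\kappa$. As $Z$ is proper over the complete local ring $R$, there is an open and closed subscheme $Z' \subseteq Z$ with $Z'_\kappa = q(U_\kappa)$ \cite[IV.18.5.19]{ega}. We claim that $U = q^{-1}(Z')$.

If $y \in U$, then $q(y)$ specializes to a point of $q(U_\kappa)$ by proposition \ref{models}.iii. So $q(y) \in Z'$.

Conversely, let $q(y) \in Z'$. Consider the closure in $Y^{\sst}$ of the orbit of $y$. It is invariant and irreducible, and its image under $q$ is a nonempty closed subset of $Z'$. By properness, this image meets $Z'_\kappa$. So the orbit closure contains a point of $U_\kappa$, and its generic point lies in $U$ by lemma \ref{induce}. The module at this generic point is isomorphic to the one at $y$ over a common extension field. Hence $y \in U$.
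\end{proof}

We give $U$ the structure of an open subscheme. Let $U^{\st} \subseteq U$ be the $\theta$-stable locus. The following is our main theorem.

\begin{thm} \label{main}
Let $A$ be a graded algebra or a $\ZZ$-algebra over an excellent ring $B$. Suppose that $A$ has a centrally finite specialization, and let $P > 0$ be a polynomial.
\begin{itemize}
\item[i)] The scheme $\coarseM_{A;P} := q(U)$ is projective over $B$.
\item[ii)] It corepresents the functor $\calM_{A;P}$ of semistable modules with Hilbert polynomial $P$.
\item[iii)] Its points over an algebraically closed field correspond bijectively to the S-equivalence classes of such modules.
\item[iv)] The open subscheme $\coarseM^{\st}_{A;P} := q(U^{\st})$ is a coarse moduli scheme for the stable modules.
\item[v)] If $B$ is an algebraically closed field, then $U^{\st} \to \coarseM^{\st}_{A;P}$ is a geometric quotient and a principal $G/\Gm$-bundle.
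\end{itemize}
\end{thm}
\begin{proof}
i) By theorem \ref{clopen}, $U$ and its complement are disjoint closed invariant subsets. So $q(U)$ is open and closed in $Z$, and its preimage is $U$.

ii) We show that every family $\calE \in \calM_{A;P}(S)$ has the same tail as a family of $m$-models.

Let $s \in S$. By proposition \ref{models}.ii, there is an $m' \geq m$ such that $\calE_{\geq m'}$ has locally free components and its fibre at $s$ is an $m'$-model. Choose $N'$ so large that the results of this section apply to $(m', N')$, and that $\calE_{\geq m'}$ is generated in degrees at most $N'$. By theorem \ref{clopen} and lemma \ref{induce} for $(m', N')$, the module induced from $\bigoplus_{n=m'}^{N'} \calE_n$ is a family of $m'$-models over a connected open neighbourhood of $s$. It maps onto $\calE_{\geq m'}$. The ranks of corresponding components agree at $s$, so this map is an isomorphism over that neighbourhood.

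The same then holds for every larger $m'$, by proposition \ref{models}.ii. As $S$ is quasi-compact, one $m'$ works on all of $S$. Lemma \ref{local}.ii now extends $\calE_{\geq m'}$ to a family of $m$-models. By the same lemma, every family of $m$-models is recovered from its tail by the operation $(-)^+$. So the extension is unique.

By lemma \ref{induce}, truncation and $\Ind$ are mutually inverse equivalences between families of $m$-models and families of truncated modules that come from $U$ Zariski-locally. Local choices of bases therefore give morphisms to $U$ that differ by the action of $G$. Their compositions with $q$ glue, and they define a natural transformation from $\calM_{A;P}$ to $\coarseM_{A;P}$.

Any other natural transformation to a scheme can be evaluated on the induced family over $U$. This gives an invariant morphism on $U$, which factors uniquely through the categorical quotient $\coarseM_{A;P}$.

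iii) Let $E$ be an $m$-model over an algebraically closed field. Choose a Jordan--H\"older filtration, with factors $E^1, \ldots, E^t$. By lemma \ref{graded}, $\bigoplus_i E^i$ is an $m$-model. Its truncation is $\theta$-semistable, so each $E^i_{\leq N}$ is $\theta$-semistable with $\theta = 0$. We claim that $E^i_{\leq N}$ is $\theta$-stable.

Otherwise it has a nonzero proper submodule $M'$ with $\theta(M') = 0$; let $M''$ be the quotient. Replace the summand $E^i_{\leq N}$ of $\bigoplus_j E^j_{\leq N}$ by $M' \oplus M''$. The result is S-equivalent to $E_{\leq N}$, so it lies in $U$. Consequently $\Ind M'$ and $\Ind M''$ are nonzero direct summands of an $m$-model. Both have $\delta = 0$ and positive $r$, and
\[
r(\Ind M') + r(\Ind M'') = r(E^i).
\]
The image $H$ of $\Ind M' \to E^i$ is nonzero, so $P(H) \neq 0$. The kernel of this map has $\delta \leq 0$, so $\delta(H) \geq 0$. Since $r(H) < r(E^i)$, this contradicts the stability of $E^i$ and proves the claim.

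Thus $\bigoplus_i E^i = \Ind(\gr E_{\leq N})$. It follows that two $m$-models are S-equivalent if and only if their truncations are. This gives iii.

iv) The proof of iii shows that $E$ is stable if and only if $E_{\leq N}$ is $\theta$-stable. The complement of $U^{\st}$ is closed and invariant, and it is a union of fibres of $q$. So $q(U^{\st})$ is open, with preimage $U^{\st}$. The proof of ii applies over this open subscheme. Finally, S-equivalent stable modules have the same tail.

v) Here we argue as in \cite[Theorem 2.4]{hs}. The points of $U^{\st}$ are properly stable for $G/\Gm$ \cite[Proposition 3.1]{king}. So the quotient is geometric, and the action is proper \cite[Corollary 2.5]{git}. The scheme-theoretic stabilizer in $G$ of a $\theta$-stable module is the unit group of its endomorphism algebra, which is $\Gm$. Hence $G/\Gm$ acts freely, and \cite[Proposition 0.9]{git} applies.
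\end{proof}

\section{Generically simple modules and examples} \label{examples}

Let $A$ be an infinite-dimensional prime graded algebra over an algebraically closed field $k$, and suppose that $A$ has a centrally finite specialization.

For every extension field $K$, the algebra $A_K$ is graded-prime. Indeed, suppose that $x A_K y = 0$ with $x$ and $y$ homogeneous and nonzero. Choose a valuation ring of $K$ containing $k$ with residue field $k$, and rescale $x$ and $y$ to have nonzero reductions. These reductions contradict the primeness of $A$.

By section \ref{modules}, $A_K$ is noetherian for graded left ideals. The graded Goldie theorem \cite[Theorem 1]{gs} shows that inverting its homogeneous regular elements gives a graded-simple, graded-artinian ring $Q(A_K)$.

A finitely generated graded module $E$ is \emph{torsion free} if $E \to Q(A_K) \otimes E$ is injective. It is \emph{generically simple} if $Q(A_K) \otimes E$ is a simple graded module. A \emph{family} of generically simple torsion free modules is defined as in section \ref{modules}, by requiring each geometric fibre to have the same tail as such a module.

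\begin{thm} \label{simple}
For every polynomial $P$, the generically simple torsion free $A$-modules with Hilbert polynomial $P$ have a coarse moduli scheme which is projective over $k$. It is the geometric quotient of a quasiprojective scheme by $G/\Gm$, and the quotient morphism is a principal bundle.
\end{thm}
\begin{proof}
Let $d$ be the degree of $P(A)$, and form $r(H)$ with respect to this degree. In the original grading,
\[
\sum_{n \leq x} \dim H_n = r(H)\, \frac{(x/D)^{d+1}}{(d+1)!} + O(x^d).
\]
So $r$ is invariant under shifts. It follows that $r(A_K/A_K a) = 0$ for every homogeneous regular element $a$. Hence $r$ vanishes on finitely generated torsion modules, and $r(H)$ depends only on $Q(A_K) \otimes H$. All simple graded $Q(A_K)$-modules are shifts of each other. Thus
\[
r(H) = r_0 \cdot \operatorname{length} \big( Q(A_K) \otimes H \big),
\]
where $r_0$ is the least positive value of $r$. This number does not depend on $K$, because every finitely generated $A_K$-module specializes to a finitely generated $A$-module with the same Hilbert function.

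We may assume that $P$ has degree $d$ and leading coefficient $r_0/d!$; otherwise the moduli functor is empty. Let $E$ be a module with Hilbert polynomial $P$ over an algebraically closed field. It is generically simple by the formula above.

If $E$ is torsion free, then every nonzero submodule $H$ has $r(H) = r_0$. So $\delta(H) = P(H) - P \leq 0$, with equality only if $P(H) = P$. Hence $E$ is stable. Conversely, if $E$ is semistable, then its torsion submodule $H$ satisfies $P(H) = \delta(H) \leq 0$, so $H$ has finite length.

Thus our moduli functor is $\calM_{A;P}$, and all its points are stable. Now apply theorem \ref{main}.
\end{proof}

\begin{rem} \upshape
Let $\calA$ be a coherent torsion free sheaf of algebras with central simple generic fibre on an integral projective scheme $X$. Then $A := \bigoplus_{n \geq 0} H^0(X, \calA(n))$ is prime and centrally finite. Tails of families of $A$-modules correspond to flat families of coherent $\calA$-modules. So the projective coarse moduli scheme of \cite[Theorem 2.4]{hs} is the case $R = k$ of theorem \ref{simple}.
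\end{rem}

\begin{prop} \label{list}
The following algebras over a field $k$ have a centrally finite specialization.
\begin{itemize}
\item[i)] The Rees algebra $\bigoplus_{n \geq 0} \Lambda_{\leq n} z^n$ of a filtered algebra $\Lambda$, if the $\Lambda_{\leq n}$ are finite-dimensional and $\gr \Lambda$ is centrally finite.
\item[ii)] Every graded algebra with homogeneous generators $y_1, \ldots, y_b$ of positive degrees and the following properties. The ordered monomials in the $y_i$ form a basis. There are positive integer weights $w_i$ and scalars $q_{ij} \in k^*$ such that, for $i < j$, the element $y_j y_i - q_{ij} y_i y_j$ is a linear combination of ordered monomials of weight less than $w_i + w_j$.
\item[iii)] The Sklyanin algebras of \cite{tvdb}, in every dimension.
\item[iv)] All graded factor algebras of the algebras in i--iii.
\item[v)] For $k = \kappa((t))$, the generic fibre of any graded algebra or $\ZZ$-algebra over $\kappa[[t]]$ whose closed fibre is a centrally finite graded algebra.
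\end{itemize}
\end{prop}
\begin{proof}
i) The spaces $\sum_{i \leq n} t^i \Lambda_{\leq i}[t]\, z^n \subseteq \Lambda[t,z]$ form a graded algebra over $k[t]$ with free components. Its fibre at $t = 0$ is $(\gr \Lambda)[z]$. Over $k(t)$, it is the base change of the Rees algebra. Take $R := k[t]_{(t)}$.

ii) Let $B_0 \subseteq k$ be the finitely generated ring generated by the $q_{ij}^{\pm 1}$ and the coefficients of the given relations. By induction on the weight and the number of inversions, every word of weight $w$ is a $B_0$-linear combination of ordered monomials of weight at most $w$. So the ordered monomials in the elements $u_i := t^{w_i} y_i$ are a basis of a graded algebra $A'$ over $B_0[t]$. Over $k(t)$, it is the base change of the given algebra.

Let $R$ be the localization of $B_0[t]$ at a maximal ideal containing $t$. Its residue field is finite. In the closed fibre of $A'$, we therefore have $u_j u_i = q_{ij} u_i u_j$ with roots of unity $q_{ij}$. Suitable powers of the $u_i$ are central, so this fibre is centrally finite.

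iii) A Sklyanin algebra is given by an elliptic curve, a line bundle and a translation. Tate and Van den Bergh \cite{tvdb} construct these algebras over a base scheme. They prove that the result is flat over the base, and that a fibre is finite over its centre if the translation has finite order. Spread out the data over a finitely generated subring of $k$, and localize at a maximal ideal. The residue field is finite, so there the translation has finite order.

iv) In i--iii, the algebra $A'$ is graded. After a field extension, the ideal $I$ in question is defined over a finitely generated extension of a residue field of $R$, because $I$ is finitely generated. So it is defined over the quotient field of a test ring $V$. The algebra $A'_V/(I \cap A'_V)$ has free components, and its closed fibre is a factor of a centrally finite algebra.

v) This is immediate from definition \ref{hypothesis}.
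\end{proof}

Part i covers the homogenizations of enveloping algebras of finite-dimensional Lie algebras, of Weyl algebras, and of symplectic reflection algebras. Part ii covers all quantum projective spaces. It also covers the algebra of quantum matrices for every $q$, with weight $ij$ for the generator $y_{ij}$. In the situation of part v, theorem \ref{main} applies over $\kappa[[t]]$ itself. It gives a single projective scheme which contains the moduli of the original algebra in its closed fibre and those of the deformation in its generic fibre.

\begin{rem} \upshape
Let $k$ be algebraically closed, let $\Lambda$ be as in part i, and let $H$ be a simple $\Lambda$-module with a good filtration. Every nonzero submodule of its Rees module is the Rees module of another good filtration on $H$. So its Hilbert polynomial has the same leading term, and the Rees module is stable. Hence the simple $\Lambda$-modules with a good filtration of fixed Hilbert polynomial have presentations of bounded size and degree, and they define points of the projective scheme $\coarseM_{A;P}$. This applies to simple $\mathcal D$-modules on affine space of any dimension, whether holonomic or not.
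\end{rem}

\begin{rem} \upshape
The bounds $m_0$ and $c$ come from the chosen specialization, and our method does not work without one. We do not know whether every noetherian Artin--Schelter regular algebra has a centrally finite specialization, or whether theorem \ref{main} holds for all such algebras. Nor have we shown that the bounds can be chosen uniformly over the whole parameter space of the Sklyanin algebras of a given dimension.
\end{rem}

\end{document}
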